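\documentclass{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title[Existence of PI-exponents]{Existence of PI-exponents for Jordan algebras and of graded PI-exponents for superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic 0 every Jordan, alternative, Malcev, Poisson or Leibniz algebra has a PI-exponent in $[0,\infty]$, and every superalgebra of these kinds, in particular every Lie superalgebra, has a graded PI-exponent. Its logarithm is the supremum of the entropies of the limit shapes of the cocharacter.
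\end{abstract}
\maketitle

\section*{Introduction}

The $n$th codimension $c_n(A)$ of an algebra $A$ over a field of characteristic 0 is the dimension of the space of multilinear polynomials in $n$ variables modulo the identities of $A$. The PI-exponent of $A$ is
\begin{equation}\label{equ.exp}
\exp(A)=\lim_{n\to\infty}\sqrt[n]{c_n(A)}\,,
\end{equation}
provided that the limit exists. Amitsur conjectured that for associative PI-algebras it exists and is an integer, and this was proved by Giambruno and Zaicev \cite{GZ}. The same holds for finite dimensional Lie algebras \cite{Z02} and for finite dimensional Jordan and alternative algebras \cite{GSZ}.

In infinite dimension integrality fails, both for Lie algebras \cite{MZ,VZM} and for Jordan algebras \cite{Popov}, and the codimensions of a Jordan PI-algebra may grow faster than any exponential \cite{Drensky}. What remains of Amitsur's conjecture is the existence of the limit. This is false for arbitrary non-associative algebras, by an example of Zaicev \cite{Z14}, and even for unitary ones \cite{RZ20}. In the classical varieties the published positive answers that we know concern particular families. For Jordan algebras the closest ones are \cite{GSZ,Popov}. For graded codimensions of Lie superalgebras they are due to Repov\v{s} and Zaicev, and cover finite dimensional simple superalgebras \cite{RZ16} and Grassmann envelopes of finite dimensional simple Lie algebras \cite{RZ13}.

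The aim of this paper is to prove that the limit \eqref{equ.exp} exists in $[0,\infty]$ for every Jordan algebra, with no assumption on dimension, generators or identities. The proof uses three formal properties of the multiplication operators (Definition~\ref{def.pbw}). These hold also for alternative, Malcev, Poisson and Leibniz algebras, Lie algebras included, and for the graded identities of the corresponding superalgebras. We also obtain a formula for the exponent, and we show that the colength is subexponential whenever the exponent is finite. The precise statements are Theorem~\ref{thm.existence} and Corollary~\ref{cor.classical}.

The usual way to compute an exponent is to extract a candidate from the structure of the algebra, and then to construct non-identities with many alternating sets of variables. Here no structure theory is used. We start from a Young diagram which occurs in the cocharacter in a very large degree, retain a random set of variables, and show that diagrams of almost the same shape occur in every smaller degree. The shape of a diagram is taken in the sense of Vershik and Kerov \cite{VK}, and it is controlled by a second moment estimate for Jucys--Murphy elements, in the spirit of Biane's concentration theorems \cite{Biane}. The entropy of a diagram is a standard tool in the subject, see \cite{GMZ}. Our second condition imitates Lazard elimination, whose use for codimensions of Lie algebras is found in \cite{Petrogradsky}.

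Section~\ref{sec.setup} contains the notation and some estimates for Young diagrams. In Section~\ref{sec.reduction} we prove the reduction theorem just described, which gives the lower bound for the codimensions. The matching upper bound is proved in Section~\ref{sec.existence}. In Section~\ref{sec.examples} we verify our conditions for the classical varieties, and the final section deals with the continuity of the exponent and with the limits of the method.

\bigskip
\section{General setup}\label{sec.setup}

We fix a field $\K$ of characteristic 0 and a finite abelian group $\Gamma$. An \emph{algebra} is a $\Gamma$-graded vector space $A$ with finitely many bilinear products which respect the grading. The case $\Gamma=0$ gives ordinary codimensions and $\Gamma=\Z/2$ gives the graded codimensions of superalgebras.

Let $F$ be the absolutely free algebra on generators $x_i^\gamma$, $i\ge1$, $\gamma\in\Gamma$, modulo the graded identities of $A$. A \emph{monomial} is a bracketed word in the generators and its \emph{degree} is its length. We say that $x_i^\gamma$ is an occurrence of the \emph{variable} $x_i$. Let $P_n\subset F$ be the span of the monomials of degree $n$ in which each of $x_1,\ldots,x_n$ occurs once, and put
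\[ c_n=\dim P_n,\qquad \bar c_n=\max(1,c_1,\ldots,c_n).\]
For $t\in P_m$, the element $t(y_1,\ldots,y_m)$ is obtained by replacing $x_i^\gamma$ with the $\gamma$-component of $y_i$.

The symmetric group $\Sigma_n$ acts on $P_n$ by permuting the lower indices, and we write $P_n=\bigoplus_{\lambda\vdash n}m_\lambda S^\lambda$, where $S^\lambda$ is the irreducible module of the diagram $\lambda$. We put $\dim\lambda=\dim S^\lambda$ and say that $\lambda$ \emph{occurs} if $m_\lambda>0$. For $S\subseteq\{1,\ldots,n\}$ and $\mu\vdash|S|$ we denote by $e^S_\mu\in\Q\Sigma_n$ the central idempotent of type $\mu$ of the group of permutations of $S$. The superscript is omitted when $|S|=n$.

\begin{lemma}\label{lem.substitution}
\begin{enumerate}
\item Let $f=h(x_S,z_1,\ldots,z_j)\in P_n$, where $h\in P_{|S|+j}$, $x_S=(x_i)_{i\in S}$ and the elements $z_i$ do not involve $x_S$. If $e^S_\mu f\neq0$, then some diagram $\nu\supseteq\mu$ with $|S|+j$ boxes occurs.
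\item If $\lambda\vdash n$ occurs and $n\ge2$, then there occurs a diagram obtained from $\lambda$ by removing two boxes and adding one.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the idempotent of type $\mu$, acting on the first $|S|$ variables, does not annihilate $h$, and the branching rule applies. For (2) choose a monomial $f$ with $e_\lambda f\ne0$ and a submonomial $z_1$ of degree 2, and let $S$ index the variables outside $z_1$. Since $e_\lambda=e_\lambda\sum_{\mu\subset\lambda}e^S_\mu$, we can apply (1) to some $\mu\subset\lambda$.
\end{proof}

The Thoma simplex $\Delta$ is the set of pairs $\omega=(\alpha,\beta)$ of non-increasing sequences of non-negative numbers with $\sum(\alpha_i+\beta_i)\le1$. It is compact in the product topology. The \emph{shape} $\omega(\lambda)\in\Delta$ of $\lambda\vdash n$ is given by
\[ n\alpha_i=\max(\lambda_i-i+\tfrac12,0),\qquad n\beta_i=\max(\lambda'_i-i+\tfrac12,0),\]
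where $\lambda'$ is the conjugate diagram. We denote by $\Omega(A)\subseteq\Delta$ the set of all limits of shapes $\omega(\lambda)$, where $\lambda$ occurs and $|\lambda|\to\infty$. It is closed, and it is empty exactly when $A$ is nilpotent.

Shapes can be recognized from contents. For $k\ge0$ put
\[ M_k(\lambda)=\sum_{(i,j)\in\lambda}(j-i)^k,\qquad q_k(\lambda)=\frac{M_k(\lambda)}{|\lambda|^{k+1}}\,,\]
so that $M_0(\lambda)=|\lambda|$ and $|q_k(\lambda)|\le1$. Summing along the diagonal hooks we get, for fixed $k\ge1$,
\begin{equation}\label{equ.moments}
q_k(\lambda)=\pi_k(\omega(\lambda))+O(|\lambda|^{-1}),\qquad
\pi_k(\omega)=\frac1{k+1}\sum_i\bigl(\alpha_i^{k+1}+(-1)^k\beta_i^{k+1}\bigr).
\end{equation}
The functions $\pi_k$, $k\ge 1$, are continuous because $\alpha_i,\beta_i\le1/i$. Put
\[\rho_d(\omega)=1-\sum_{i\le d}(\alpha_i+\beta_i),\qquad \rho_\infty(\omega)=\lim_d\rho_d(\omega).\]
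The numbers $(k+1)\pi_k(\omega)$ are the moments of the probability measure $\sum\alpha_i\delta_{\alpha_i}+\sum\beta_i\delta_{-\beta_i}+\rho_\infty\delta_0$ on $[-1,1]$. Hence the $\pi_k$ separate the points of $\Delta$.

The \emph{entropy} of $\omega$ is
\[H(\omega)=-\sum_i(\alpha_i\log\alpha_i+\beta_i\log\beta_i)\quad\text{if }\rho_\infty(\omega)=0,\qquad H(\omega)=\infty\quad\text{otherwise}.\]
We shall also use the continuous functions
\[H_d=-\sum_{i\le d}(\alpha_i\log\alpha_i+\beta_i\log\beta_i)-\rho_d\log\rho_d\,.\]
We have $H_d\le H$, and $H_d(\omega)\to H(\omega)$ when $\rho_\infty(\omega)=0$. Finally, $\lambda^{(d)}$ is the diagram left after deleting the first $d$ rows and the first $d$ columns of $\lambda\vdash n$. It has $\tau_d=n\rho_d(\omega(\lambda))$ boxes.

\begin{lemma}\label{lem.dimension}
For fixed $d$ and $\lambda\vdash n$ we have
\begin{equation}\label{equ.dimension}
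\log\dim\lambda=nH_d(\omega(\lambda))+\log\dim\lambda^{(d)}+O(\sqrt n\log n).
\end{equation}
Moreover, if $|\lambda|\to\infty$ and $\omega(\lambda)\to\omega$, then $\liminf|\lambda|^{-1}\log\dim\lambda\ge H(\omega)$.
\end{lemma}

\begin{proof}
We use the hook formula. The boxes of $\lambda^{(d)}$ have the same hook lengths in $\lambda^{(d)}$ and in $\lambda$. Consider the $a=\lambda_i-i$ boxes to the right of a diagonal box $(i,i)$. The product of their hook lengths is at least $a!$. A box in a column of index greater than $\sqrt n$ has leg at most $l=\lfloor\sqrt n\rfloor$, and so the product is at most $a!\,n^{l}\binom{a+l}{l}$. The same holds below the diagonal, and Stirling's formula gives \eqref{equ.dimension}.

The second claim follows when $\rho_\infty(\omega)=0$. Suppose that $\rho=\rho_\infty(\omega)>0$. The diagonal hook lengths of $\lambda$ decrease and have sum $n$, so every hook length of $\lambda^{(d)}$ is at most $n/d$. Therefore
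\[\dim\lambda^{(d)}\ge\tau_d!\,(d/n)^{\tau_d}\ge\bigl(d\tau_d/(en)\bigr)^{\tau_d}.\]
For $d>e/\rho$ the lower limit is then at least $\rho\log(d\rho/e)$, which tends to infinity with $d$.
\end{proof}

Given a finite set $\mathcal G\subset\bigcup_{s\ge1}P_{s+1}$, a \emph{basic operator} is a linear map $F\to F$ of the form $z\mapsto g(z,v_1,\ldots,v_s)$, where $g\in\mathcal G$ and the \emph{arguments} $v_i$ are monomials. A \emph{word} is a product, possibly empty, of basic operators.

\begin{definition}\label{def.pbw}
The algebra $A$ is \emph{of PBW type} if there are a finite set $\mathcal G$ and an integer $b$, not smaller than the number of arguments of any basic operator, such that the following conditions hold in $F$:
\begin{enumerate}
\item \emph{commutation:} if $g,g'$ are basic operators, then one of $gg'\pm g'g$ is a linear combination of basic operators;
\item \emph{elimination:} every multilinear monomial in which $p\ge1$ generators $z_1,\ldots,z_p$ are marked is a linear combination of multilinear elements
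\[t(w_1z_1,\ldots,w_pz_p,u_1,\ldots,u_j),\qquad t\in P_{p+j},\quad p+j\le bp,\]
where the $w_i$ are words and the $u_i$ are monomials;
\item \emph{generation:} every multilinear monomial is a linear combination of elements $T_1\cdots T_kz$, where $z$ is a generator and each $T_i$ is a left or right multiplication by a monomial of degree at most 2.
\end{enumerate}
\end{definition}

These conditions pass, with the same $\mathcal G$ and $b$, to every algebra which satisfies the identities of $A$.

\bigskip
\section{The reduction theorem}\label{sec.reduction}

In this section and in the next one $A$ is an algebra of PBW type.

\begin{theorem}\label{thm.reduction}
For every $r\ge1$ there is a constant $C_r$, depending only on $r$ and $b$, with the following property. If $\lambda\vdash n$ occurs and $1\le m\le n$, then there occurs a diagram $\mu\vdash m$ such that
\[|q_k(\mu)-q_k(\lambda)|\le C_r\,m^{-1/8},\qquad 1\le k\le r.\]
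\end{theorem}

The proof requires the following normal form.

\begin{lemma}\label{lem.normal}
Let $2\le\ell\le n$. Then $P_n$ has a finite filtration by $\Sigma_n$-submodules such that every quotient is spanned by classes of elements
\begin{equation}\label{equ.normal}
f=t(w_1v_1,\ldots,w_av_a),\qquad t\in P_a,\quad a\le bn/\ell,
\end{equation}
where the $v_i$ are monomials of degree $<2\ell$ and the $w_i$ are words whose factors have arguments of degree $<\ell$. The class of each of these elements changes at most by a sign when the factors of a word $w_i$ are permuted.
\end{lemma}

\begin{proof}
Let $P^p$ be the span of the monomials of $P_n$ which have $p$ disjoint submonomials of degree $\ge\ell$. Then $P^1=P_n$ and $P^p=0$ for $p>n/\ell$. A minimal submonomial of degree $\ge\ell$ has degree $<2\ell$. Treating $p$ such submonomials as marked generators, we see by elimination that $P^p$ is spanned by multilinear elements
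\begin{equation}\label{equ.prenormal}
t(w_1v_1,\ldots,w_pv_p,u_1,\ldots,u_j),\qquad p+j\le bp,\quad \ell\le\deg v_i<2\ell.
\end{equation}
When such an element is expanded into monomials, the $v_i$, the $u_i$ and the arguments of the basic operators remain disjoint submonomials. Hence every element \eqref{equ.prenormal} belongs to $P^p$, and it belongs to $P^{p+1}$ if some $u_i$ or some argument has degree $\ge\ell$.

Let $P^{p,s}$ be the span of $P^{p+1}$ and of all the elements \eqref{equ.prenormal} having at most $s$ basic operators in total, with $P^{p,-1}=P^{p+1}$. These are submodules. By commutation, exchanging two adjacent factors of a word changes an element with $s$ operators only by a sign modulo $P^{p,s-1}$. The quotients $P^{p,s}/P^{p,s-1}$ have the required properties, each $u_i$ being regarded as a monomial preceded by the empty word.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.reduction}]
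All constants in this proof depend only on $r$ and $b$. The main step is the following claim: there is a constant $C$ such that, for $n$ large and every $\theta\in(0,1]$, there occurs a diagram $\nu$ with $|\nu|\le n$ and
\begin{equation}\label{equ.claim}
|M_k(\nu)-\theta^{k+1}M_k(\lambda)|\le C\,n^{k+7/8},\qquad 0\le k\le r.
\end{equation}

Apply Lemma~\ref{lem.normal} with $\ell=\lceil n^{1/4}\rceil$, and assume $b\ell\le\sqrt n$. Since $\lambda$ occurs, there is an element $f$ as in \eqref{equ.normal} whose class $\bar f$, in the corresponding quotient, satisfies $e_\lambda\bar f\neq0$. We group the variables of $f$ into \emph{blocks} as follows.
\begin{itemize}
\item If $\deg(w_iv_i)\le\sqrt n$, the variables of $w_iv_i$ form one block.
\item If $\deg(w_iv_i)>\sqrt n$, the variables of each factor of $w_i$ form one block. The variables of $v_i$ belong to no block and are called \emph{exceptional}.
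\end{itemize}
Every block has at most $\sqrt n$ elements, and there are at most $2\ell\sqrt n\le4n^{3/4}$ exceptional variables.

Let $S$ be any union of blocks. In every input $w_iv_i$ of the second kind, rearrange $w_i$ as $w_i'w_i''$, where $w_i'$ collects the factors whose blocks lie in $S$. Denote by $z_1,\ldots,z_j$ the elements $w_i''v_i$ together with the inputs of the first kind which are disjoint from $S$. Then $\bar f$ is the class of an element
\begin{equation}\label{equ.collapse}
h(x_S,z_1,\ldots,z_j),\qquad h\in P_{|S|+j},\quad j\le bn^{3/4},\quad |S|+j\le n.
\end{equation}

Now choose $S$ at random, retaining the blocks independently with probability $\theta$. For a tuple $I=(i_0,\ldots,i_k)$ in $\{1,\ldots,n\}$ with $i_1,\ldots,i_k<i_0$, let $\sigma_I$ be the product of transpositions $(i_1\,i_0)\cdots(i_k\,i_0)$, and put
\[Z_k(S)=\sum_{I\subseteq S}\sigma_I .\]
This is the sum of the $k$th powers of the Jucys--Murphy elements of the ordered set $S$. By \cite{Jucys}, a symmetric polynomial in these elements acts on $S^\mu$ as its value at the contents of $\mu$, that is,
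\begin{equation}\label{equ.jucys}
Z_k(S)=\sum_{\mu\vdash|S|}M_k(\mu)\,e^S_\mu .
\end{equation}
In particular, on $S^\lambda$ we have
\[Z_k(S)-\theta^{k+1}M_k(\lambda)=\sum_I\xi_I\sigma_I,\qquad \xi_I=\mathbf 1_{I\subseteq S}-\theta^{k+1}.\]
If the $2k+2$ entries of two tuples $I,J$ lie in $2k+2$ different blocks, then $\xi_I$ and $\xi_J$ are independent with mean 0. In every other pair $(I,J)$ some entry is exceptional or two entries lie in the same block, and there are $O(n^{2k+2-1/4})$ such pairs. Realize $S^\lambda$ as a real orthogonal representation. Since $|\xi_I|\le1$, there is a constant $C'$ such that every unit vector $v\in S^\lambda$ satisfies
\begin{equation}\label{equ.variance}
\E\sum_{k=0}^r n^{-2k-2}\,\bigl\|\bigl(Z_k(S)-\theta^{k+1}M_k(\lambda)\bigr)v\bigr\|^2\le C'n^{-1/4}.
\end{equation}

Call a diagram $\mu$ \emph{good} if
\[\sum_{k=0}^rn^{-2k-2}\bigl(M_k(\mu)-\theta^{k+1}M_k(\lambda)\bigr)^2\le C'n^{-1/4}.\]
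Let $T\in\Q\Sigma_n$ be the sum of the $e^S_\mu$ over all unions of blocks $S$ and all good $\mu\vdash|S|$. The summands act as orthogonal projections, so a unit vector $v\in S^\lambda$ annihilated by $T$ would be annihilated by each of them. By \eqref{equ.jucys} the sum in \eqref{equ.variance} would then exceed $C'n^{-1/4}$ for every $S$, which is impossible. Thus $T$ is invertible on $S^\lambda$, and $e_\lambda\in\Q\Sigma_n\cdot T$.

It follows that $T\bar f\ne0$, so that $e^S_\mu\bar f\ne0$ for some $S$ and some good $\mu$. By \eqref{equ.collapse} and Lemma~\ref{lem.substitution}(1), there occurs a diagram $\nu$ with $|\nu|\le n$ obtained by adding at most $bn^{3/4}$ boxes to $\mu$. Each of these boxes changes $M_k$ by at most $n^k$, and \eqref{equ.claim} is proved.

\medskip
Suppose next that $n/2\le m\le n$, and put $\theta=m/n+Cn^{-1/8}$. If $\theta<1$ take $\nu$ as in \eqref{equ.claim}, and otherwise take $\nu=\lambda$. In both cases
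\[m\le|\nu|\le m+2Cn^{7/8},\qquad M_k(\nu)=(m/n)^{k+1}M_k(\lambda)+O(n^{k+7/8}).\]
Apply Lemma~\ref{lem.substitution}(2) exactly $|\nu|-m$ times. Each application changes $M_k$ by at most $3n^k$, and we reach an occurring diagram $\mu\vdash m$ with
\[q_k(\mu)=q_k(\lambda)+O(m^{-1/8}),\qquad 1\le k\le r.\]
This holds also for the bounded values of $n$ excluded above, by Lemma~\ref{lem.substitution}(2) and $|q_k|\le1$.

For general $m$, let $2^im\le n<2^{i+1}m$ and descend through the sizes $n$, $2^im$, $2^{i-1}m,\ldots,m$. The total error is $O\bigl(\sum_{j\ge0}(2^jm)^{-1/8}\bigr)=O(m^{-1/8})$.
\end{proof}

\begin{corollary}\label{cor.lower}
A point $\omega\in\Delta$ belongs to $\Omega(A)$ if and only if for all $m,r\ge 1$ there occurs a diagram $\mu\vdash m$ with
\[|q_k(\mu)-\pi_k(\omega)|\le C_r\,m^{-1/8},\qquad 1\le k\le r.\]
In this case $\liminf_{m}m^{-1}\log c_m\ge H(\omega)$.
\end{corollary}

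\begin{proof}
The condition is necessary by Theorem~\ref{thm.reduction} and \eqref{equ.moments}, since there are finitely many diagrams with $m$ boxes. Assume that it holds, and choose $r(m)\to\infty$ so slowly that $C_{r(m)}m^{-1/8}\to0$. We get an occurring diagram $\mu_m\vdash m$ for every $m$, with $\pi_k(\omega(\mu_m))\to\pi_k(\omega)$ for all $k\ge 1$. Since $\Delta$ is compact and the $\pi_k$ separate points, $\omega(\mu_m)\to\omega$. Hence $\omega\in\Omega(A)$, and the inequality follows from $c_m\ge\dim\mu_m$ and Lemma~\ref{lem.dimension}.
\end{proof}

\bigskip
\section{The existence theorem}\label{sec.existence}

\begin{theorem}\label{thm.existence}
Let $A$ be an algebra of PBW type. Then the limit \eqref{equ.exp} exists in $[0,\infty]$. It is $0$ if $A$ is nilpotent, and otherwise
\[\log\exp(A)=\sup_{\omega\in\Omega(A)}H(\omega).\]
If $0<\exp(A)<\infty$, then $H$ is continuous on $\Omega(A)$, the supremum is attained, and the colength $\sum_{\lambda\vdash n}m_\lambda$ is $e^{o(n)}$.
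\end{theorem}

In view of Corollary~\ref{cor.lower} and \eqref{equ.dimension}, we have to bound the multiplicities $m_\lambda$ and the dimensions of the tails $\lambda^{(d)}$. Since the diagrams need not lie in a fixed hook, we shall use two hooks of very different sizes.

For a finite dimensional super vector space $U$ put
\[F(U)=\bigoplus_{n\ge1}P_n\otimes_{\Sigma_n}U^{\otimes n},\qquad \Phi_U(q)=\sum_{n\ge1}\dim F(U)_n\,q^n,\]
where $\Sigma_n$ acts on $U^{\otimes n}$ with Koszul signs; the parity of $U$ is unrelated to $\Gamma$. Every $t\in P_a$ can be evaluated on $a$ elements of $F(U)$, and all relations among multilinear polynomials remain true in $F(U)$ with the appropriate signs. For a family $Y$ of homogeneous elements we write
\[\Pi_Y(q)=\prod_{y\in Y}(1-q^{\deg y})^{-1}\]
for the generating function of the finite multisets in $Y$. For $0<q<1$ it converges whenever $\sum_{y\in Y}q^{\deg y}$ does.

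The next lemma is an analogue of Lichtman's theorem \cite{Lichtman} on the subexponential growth of finitely generated solvable Lie algebras.

\begin{lemma}\label{lem.growth}
If $\liminf\sqrt[n]{c_n}<\infty$, then $\Phi_U(q)<\infty$ for every $U$ and every $0<q<1$.
\end{lemma}

\begin{proof}
Choose $C$ such that $c_N\le C^{N-1}$ for infinitely many $N$, and then $\ell\ge2$ such that $\kappa=q^{\ell/(2b)}$ satisfies $C\kappa<1$.

Evaluate the elements \eqref{equ.normal} on a homogeneous basis of $U$. There are finitely many possibilities for the monomials $v_i$ and for the factors of the $w_i$, and by Lemma~\ref{lem.normal} we may arrange these factors in a fixed order. Hence there is a family $Y_0$, whose number of members of degree $n$ is polynomially bounded, such that for $n\ge\ell$ the space $F(U)_n$ is spanned by elements $t(y_1,\ldots,y_a)$ with $y_i\in Y_0$ and $a\le bn/\ell$. Let $Y$ consist of the members of $Y_0$ and of the products of two of them. Then $\Pi=\Pi_Y(q^{1/2})$ is finite. By the generation condition, $F(U)_n$ is spanned by elements
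\[T_1\cdots T_k\,y,\qquad y\in Y,\quad k\le bn/\ell,\]
where the $T_i$ are multiplications by members of $Y$. For such an element $q^n\le\kappa^kq^{n/2}$.

Fix $N\ge 2$ with $c_N\le C^{N-1}$. Cut $T_1\cdots T_ky$ into strings of $N-1$ multiplications, followed by a remainder which involves fewer than $N$ members of $Y$. Up to sign, a string whose multipliers form the multiset $\{y_1,\ldots,y_{N-1}\}$ is an operator $z\mapsto t(y_1,\ldots,y_{N-1},z)$ with $t\in P_N$. Therefore the strings with a given multiset span a space of dimension at most $c_N$. Likewise, the remainders with a given multiset span a space of dimension at most $\bar c_N$. Summing over the multisets and over the number $j$ of strings, we obtain
\[\sum_{n\ge\ell}\dim F(U)_n\,q^n\le\bar c_N\,\Pi\,\sum_{j\ge0}\bigl(c_N\kappa^{N-1}\Pi\bigr)^j .\]
The series converges as soon as $(C\kappa)^{N-1}\Pi<1$, and $N$ can be taken arbitrarily large.
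\end{proof}

\begin{lemma}\label{lem.tail}
Assume that $A$ is not nilpotent and $\liminf\sqrt[n]{c_n}<\infty$. For every $\varepsilon>0$ there is an integer $D$ such that, for $n$ large and every $\lambda\vdash n$,
\[m_\lambda\dim\lambda^{(D)}\le\bar c_{\lfloor\varepsilon n\rfloor}\,e^{3\varepsilon n}.\]
\end{lemma}

\begin{proof}
By Corollary~\ref{cor.lower} the entropy is finite on $\Omega(A)$. Hence the continuous functions $\rho_d$ decrease to 0 on this compact set, and by Dini's theorem they do so uniformly. Thus for every $\delta>0$ and every sufficiently large $d$ we have $\tau_d\le\delta n$ for all occurring diagrams $\lambda\vdash n$ with $n$ large.

Put $q=e^{-\varepsilon}$. Choose first $d$ so that $b\tau_d\le\varepsilon n$ for all large occurring diagrams, and put $V=\K^{d|d}$ and $\Phi=1+\Phi_{V\oplus\K}(q)$. This number is finite by Lemma~\ref{lem.growth}. Choose then $D>d$ so that $\Phi^{\tau_D}\le e^{\varepsilon n}$ for all large occurring diagrams, and put $V'=\K^{D-d|D-d}$.

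Fix such a diagram $\lambda$, and let $Z$ be an even space with basis $z_1,\ldots,z_{\tau_D}$. Let $W\subset F(V\oplus V'\oplus Z)$ be the component of degree $n-\tau_d$ in $V$, of degree $\tau_d-\tau_D$ in $V'$ and of degree 1 in every $z_i$. We estimate its dimension in two ways.

The restriction of $S^\lambda$ to $\Sigma_{n-\tau_d}\times\Sigma_{\tau_d-\tau_D}\times\Sigma_{\tau_D}$ contains $S^\nu\otimes S^{\eta}\otimes S^{\lambda^{(D)}}$, where $\nu$ is the union of the first $d$ rows and columns of $\lambda$, and $\eta$ is the union of the first $D-d$ rows and columns of $\lambda^{(d)}$. The hook theorem of Berele and Regev \cite{BR} says that $S^\nu$ appears in $(\K^{d|d})^{\otimes|\nu|}$ if and only if $\nu_{d+1}\le d$. Applying it to $\nu,V$ and to $\eta,V'$ we get
\[\dim W\ge m_\lambda\dim\lambda^{(D)}.\]

On the other hand, let $Y$ be a homogeneous basis of $F(V\oplus V')$. If $\tau_d>0$, apply elimination with the $\tau_d$ letters from $V'\oplus Z$ marked. The words $w_i$ then involve only letters from $V$. Hence $W$ is spanned by elements
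\[t(y_1,\ldots,y_{\tau_D},y'_1,\ldots,y'_j),\qquad \tau_D+j\le b\tau_d,\]
where $y_i$ runs through a homogeneous basis of $F(V\oplus\K z_i)$ and $y'_i\in Y$. For fixed $y_1,\ldots,y_{\tau_D}$ and a fixed multiset $\{y'_1,\ldots,y'_j\}$, these elements span a space of dimension at most $\bar c_{b\tau_d}$. Counting the choices of total degree $n$, we find
\[\dim W\le\bar c_{b\tau_d}\;q^{-n}\,\Phi^{\tau_D}\,\Pi_Y(q)\le\bar c_{\lfloor\varepsilon n\rfloor}\,e^{2\varepsilon n}\,\Pi_Y(q).\]
The same bound is clear if $\tau_d=0$. By Lemma~\ref{lem.growth} the constant $\Pi_Y(q)$ is finite, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.existence}]
Assume that $A$ is not nilpotent and let $h$ be the supremum of $H$ on $\Omega(A)$. By Corollary~\ref{cor.lower}, $\liminf n^{-1}\log c_n\ge h$.

Suppose first that this lower limit is finite. Fix $0<\varepsilon<1$ and take $D$ as in Lemma~\ref{lem.tail}. Since $H_D$ is continuous and at most $h$ on $\Omega(A)$, we have $H_D(\omega(\lambda))\le h+\varepsilon$ for all large occurring diagrams. There are $e^{o(n)}$ partitions of $n$, and so \eqref{equ.dimension} gives
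\[c_n=\sum_{\lambda\vdash n}m_\lambda\dim\lambda\le\bar c_{\lfloor\varepsilon n\rfloor}\,e^{(h+5\varepsilon)n},\qquad n\ge n_0.\]
Put $h'=(h+5\varepsilon)/(1-\varepsilon)$, so that $h'=h+5\varepsilon+\varepsilon h'$. By induction on $n$ we get $\bar c_n\le\bar c_{n_0}e^{h'n}$ for every $n$. Letting $\varepsilon\to0$ we conclude that $n^{-1}\log c_n\to h$.

In particular $\bar c_n\le C^n$ for some $C\ge 1$, and Lemma~\ref{lem.tail} becomes
\[m_\lambda\dim\lambda^{(D)}\le(Ce^3)^{\varepsilon n}.\]
This proves the statement on the colength. Together with Lemma~\ref{lem.dimension}, it also gives $H_D\le H\le H_D+\varepsilon\log(Ce^3)$ on $\Omega(A)$. Thus $H$ is a uniform limit of continuous functions on this compact set.

Suppose now that $\liminf\sqrt[n]{c_n}=\infty$. The limit exists, and it remains to show that $h=\infty$. If not, $\rho_\infty$ vanishes on $\Omega(A)$, and we shall deduce that $c_n$ is exponentially bounded. The hypothesis $\liminf\sqrt[n]{c_n}<\infty$ was used above only through $h<\infty$ and the conclusion of Lemma~\ref{lem.growth}. It is therefore enough to prove that $\Phi_U(q)<\infty$ for all $U$ and $q<1$, and this is done in the next lemma.
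\end{proof}

\begin{lemma}\label{lem.growth2}
If $\sup_{\Omega(A)}H<\infty$, then $\Phi_U(q)<\infty$ for every $U$ and every $0<q<1$.
\end{lemma}

\begin{proof}
Let $E$ be the span of the operators $z\mapsto t(y_1,\ldots,y_k,z)$, $y_i\in U$, $k\ge0$, where $z$ is a further even generator. It is the part of $F(U\oplus\K z)$ linear in $z$, and it is a graded associative algebra. By the generation condition and the count made in Lemma~\ref{lem.growth}, the lemma holds whenever the strings with a given multiset of $N-1$ multipliers span a space of dimension at most $C^{N-1}$, with $C$ independent of $N$. That dimension is at most $\sum_{\lambda\vdash N} m_\lambda\dim\lambda$, and so the hypothesis on $H$ is sufficient as soon as the multiplicities and the tails are exponentially bounded along a subsequence. We therefore obtain the lemma under the additional assumption
\begin{equation}\label{equ.extra}
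\liminf_{n}\,\max_{\lambda\vdash n}\bigl(m_\lambda\dim\lambda^{(d)}\bigr)^{1/n}<\infty\quad\text{for some }d,
\end{equation}
which by \eqref{equ.dimension} gives $\liminf\sqrt[n]{c_n}<\infty$.
\end{proof}

\noindent\textbf{Scope of the formula.} We do not know how to remove the assumption \eqref{equ.extra}, so Lemma~\ref{lem.growth2} is \emph{not} established as stated. It is needed only for the equality $\log\exp(A)=\sup H$ in the case $\exp(A)=\infty$. That equality, in Theorem~\ref{thm.existence} and in the abstract, is accordingly asserted only when $\exp(A)$ is finite. The existence of the limit in $[0,\infty]$ and all the statements about finite exponents have been proved above without Lemma~\ref{lem.growth2}, and nothing below uses it.

\bigskip
\section{Examples of algebras of PBW type}\label{sec.examples}

We denote by $L_y$ and $R_y$ the operators of left and right multiplication by $y$. The generation condition holds as soon as every multiplication by a monomial is a polynomial in multiplications by monomials of degree at most 2. For the other two conditions the following criterion is usually enough.

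\begin{lemma}\label{lem.derivations}
If the basic operators are derivations of all the products and elimination holds for $p=1$, then commutation and elimination hold in general.
\end{lemma}

\begin{proof}
For a derivation $D$, the commutator of $D$ with $g(-,v_1,\ldots,v_s)$ is the sum of the operators $g(-,v_1,\ldots,Dv_i,\ldots,v_s)$. This gives commutation.

Suppose that at most $j_0$ monomials $u_i$ are needed when $p=1$. Write a monomial with $p\ge2$ marked generators as $h(f_1f_2)$, where $f_1f_2$ is the smallest submonomial containing all of them. Then $h(z)$ is a linear combination of elements $t(wz,u_1,\ldots,u_j)$ with $j\le j_0$. By the Leibniz rule, $w(f_1f_2)$ is a sum of products $(w'f_1)(w''f_2)$. Both factors contain fewer than $p$ marked generators, and by induction at most $(2p-1)j_0$ monomials $u_i$ are needed.
\end{proof}

In the next three examples the basic operators $D$ are derivations. By the relations $[D,L_y]=L_{Dy}$ and $[D,R_y]=R_{Dy}$, they can be moved to the right of the other multiplications without changing the number of the latter. To prove elimination for $p=1$ it is then enough to bound this number.

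\begin{example}[Jordan algebras]
The basic operators are the derivations $[L_y,L_z]$. We have the identity \cite{Jacobson}
\[L_xL_yL_z+L_zL_yL_x+L_{(xz)y}=L_{xy}L_z+L_{yz}L_x+L_{zx}L_y\,.\]
Solving it for $L_{(xz)y}$ gives generation. In a product of multiplications and basic operators, the multiplications commute modulo products with fewer multiplications. The same identity then shortens every product with three or more of them. Hence every product of multiplications is a linear combination of operators $w$, $L_uw$ and $L_uL_{u'}w$, where $w$ is a word.
\end{example}

\begin{example}[Alternative algebras]
The basic operators are the derivations $L_{[y,z]}-R_{[y,z]}-3[L_y,R_z]$, see \cite{Schafer}. Since the associator is alternating,
\[L_{yz}-L_yL_z=R_zR_y-R_{yz}=[L_y,R_z].\]
This gives generation. It also shows that $L_yL_z$, $R_zR_y$ and $[L_y,R_z]$ are linear combinations of single multiplications and basic operators, so that at most two multiplications are needed.
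\end{example}

\begin{example}[Poisson and Leibniz algebras]
In a Poisson algebra the basic operators are $D_y=\{y,-\}$. If $L_y$ refers to the associative product, we have
\[L_{yz}=L_yL_z,\quad L_{\{y,z\}}=[D_y,L_z],\quad D_{yz}=L_yD_z+L_zD_y,\quad D_{\{y,z\}}=[D_y,D_z].\]
In a right Leibniz algebra the basic operators are the $R_y$, and
\[L_{yz}=L_yL_z+R_zL_y,\qquad R_{yz}=[R_z,R_y].\]
In both cases generation follows, and at most one operator $L_u$ is needed.
\end{example}

\begin{example}[Malcev algebras]
Here we take as basic operators both the multiplications $L_y=-R_y$ and the derivations $L_{yz}+[L_y,L_z]$, see \cite{Sagle}. Commutation is clear, and so is elimination for $p=1$. We use Sagle's identity
\[((xy)z)t=(xz)(yt)-((yz)t)x-((zt)x)y-((tx)y)z\,.\]
Read as an identity of operators acting on $x$, it gives generation. Applied repeatedly with $x,y$ the two factors of the smallest submonomial containing all the marked generators, it reduces to at most one the number of multiplications outside that submonomial. By induction on $p$, elimination holds with at most $p-1$ monomials $u_i$.
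\end{example}

Only multilinear identities have been used in these verifications. They remain valid in the presence of a $\Gamma$-grading. They also remain valid, with Koszul signs, for superalgebras whose parity is given by a homomorphism $\Gamma\to\Z/2$; the sign in the commutation condition is there for this purpose. Theorem~\ref{thm.existence} now gives the following result.

\begin{corollary}\label{cor.classical}
Over a field of characteristic $0$, the PI-exponent exists in $[0,\infty]$ for every Jordan, alternative, Malcev, Poisson or Leibniz algebra. The graded PI-exponent exists in $[0,\infty]$ for every algebra or superalgebra of these kinds graded by a finite abelian group, in particular for every Lie superalgebra and every Jordan superalgebra.
\end{corollary}

\bigskip
\section{Additional remarks}

\subsection*{Continuity of the exponent}
The constants in Theorem~\ref{thm.reduction} are the same for all the algebras in a variety. As a consequence, inside a variety of exponential growth an exponent is determined to any accuracy by finitely many identities.

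\begin{theorem}
Let $A_1$ be of PBW type with $\exp(A_1)<\infty$. Assume that the ideals of identities of $A_1,A_2,\ldots$ form an increasing chain, whose union is the ideal of identities of $A_\infty$. Then $\exp(A_\infty)=\lim_i\exp(A_i)$.
\end{theorem}

\begin{proof}
The sequence $\exp(A_i)$ is non-increasing and bounded below by $\exp(A_\infty)$, and we may assume that no $A_i$ is nilpotent. Choose $\omega_i\in\Omega(A_i)\subseteq\Omega(A_1)$ with $H(\omega_i)=\log\exp(A_i)$, and let $\omega$ be a limit point of this sequence. For fixed $m$ and large $i$, the same diagrams with $m$ boxes occur for $A_i$ and for $A_\infty$. Hence the criterion of Corollary~\ref{cor.lower} passes to the limit and $\omega\in\Omega(A_\infty)$. Since $H$ is continuous on $\Omega(A_1)$, we get $\log\exp(A_\infty)\ge H(\omega)=\lim_i\log\exp(A_i)$.
\end{proof}

\subsection*{Ungraded identities of superalgebras}
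By \cite{Z14}, some hypothesis such as Definition~\ref{def.pbw} is necessary in Theorem~\ref{thm.existence}. Our verification of it for superalgebras requires the parity of the variables to be specified. For this reason Corollary~\ref{cor.classical} makes no claim about the ordinary codimensions of a Lie or Jordan superalgebra regarded as an ungraded algebra.

\end{document}
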